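\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\title[Large deviation exponents of monotone growth models]{Large deviation exponents of monotone growth models and Wolf's dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Wolf predicted that the fluctuations of a $(2+1)$-dimensional growth model are governed by the signature of the Hessian of its growth speed $v$. We prove that this is so at the level of large deviations, for every monotone, finite-range, discrete-time model with bounded gradients, in every dimension. Away from finitely many threshold levels, the probability that the height exceeds its hydrodynamic limit by a macroscopic amount is either zero or $\exp(-L^{k+o(1)})$ with $k$ an \emph{integer}. The thresholds are determined by obstacle problems for the eigenvalues of the Hessian. In dimension $2+1$, if $\det D^2v\le 0$ everywhere, the hydrodynamic limit holds with error probability $e^{-cL^2}$ for all initial profiles. If $\det D^2v>0$ at a slope where the noise affects the speed, the error probability is at least $e^{-CL}$, and no stationary state of that slope has free-field tails. The main theorem requires no integrability, convexity or smoothness. The key idea is that large deviation thresholds are viscosity solutions \emph{in the slope variable}.
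\end{abstract}

\maketitle

\section{Introduction}

On large scales, the height function of a $(d+1)$-dimensional growth model is described by a Hamilton--Jacobi equation
\begin{equation}\label{eq:HJ}
\partial_t u=v(\nabla u),
\end{equation}
where $v(p)$ is the speed of a flat interface of slope $p$. For $d=2$, Wolf \cite{Wolf} predicted that $v$ also decides the nature of the fluctuations. If $\det D^2v>0$ they should be those of the isotropic KPZ class. If $\det D^2v\le0$ they should resemble those of a Gaussian free field; this is the Anisotropic KPZ (AKPZ) class. We refer to \cite{Ton} for a precise formulation and a review.

The rigorous evidence on the AKPZ side comes from special models, starting with the interlaced particle dynamics of Borodin and Ferrari \cite{BF}. Lerouvillois and Toninelli \cite{LT} proved that this dynamics follows \eqref{eq:HJ} for all times, and Zhang \cite{Zhang} proved the same for domino shuffling. In these models both $v$ and the stationary states are explicit. The sign of $\det D^2v$ and the size of the fluctuations are computed separately, and found to agree with the prediction. Borodin and Toninelli \cite{BT} derived the sign from the assumption that \eqref{eq:HJ} preserves equilibrium limit shapes. None of this shows that the Hessian, by itself, forces anything upon the randomness of a general model.

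Here we show that it does. We consider arbitrary monotone local dynamics and determine the exponent of the probability of a macroscopic deviation. The simplest case of the result is the following. Suppose that $D^2v$ has everywhere $n_+$ positive and $n_-=d-n_+$ negative eigenvalues. Then, under a mild non-degeneracy condition, a flat interface of slope $\rho$ satisfies
\begin{equation}\label{eq:signature}
\begin{aligned}
-\log\Pb\big(H(0,t)\ge (v(\rho)+\eps)t\big)&\asymp t^{1+n_-},\\
-\log\Pb\big(H(0,t)\le (v(\rho)-\eps)t\big)&\asymp t^{1+n_+}
\end{aligned}
\end{equation}
for small $\eps>0$, as $t\to\infty$. For $d=2$ the two exponents are $1$ and $3$ in the isotropic class. In the AKPZ class both equal $2$, as for equilibrium random surfaces. Our main result, Theorem \ref{th:main}, makes no assumption on $v$. It produces Hamiltonians $v=V_0\le V_1\le\dots\le V_{d+1}$ such that the solution of $\partial_tu=V_k(\nabla u)$ is the highest profile that can be reached at cost $L^{k+o(1)}$. For $1\le k\le d$, the function $V_k$ solves an obstacle problem for the $k$-th eigenvalue of the Hessian.

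The extreme cases of \eqref{eq:signature} are classical for models with a variational formula, where $v$ is convex or concave. They go back to Kesten's work on first-passage percolation \cite{Kesten}, and in dimension $1+1$ much more is known for the exclusion process \cite{Joh,OT,QT}. For non-convex $v$ there are no optimal paths, and we know of no earlier general result that identifies these exponents.

The proof studies the threshold for deviations of cost $L^k$ as a function of the slope. If this function is strictly concave in $k$ directions, we bound the interface from above by a valley. The bottom of the valley is controlled by the law of large numbers, and its walls by the threshold itself. There is room for order $L^k$ parallel valleys and each costs order $L$ to destroy, so the threshold can be lowered. If instead the function is strictly convex in $d-k+1$ directions, a ridge sustained by a $k$-dimensional defect in space-time raises the threshold. The threshold is therefore a viscosity solution of a second order equation, and a comparison principle identifies it.

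Several ingredients have antecedents. Independent parallel regions are used in \cite{Kesten}. That bumps survive under a convex Hamiltonian and decay under a saddle is a heuristic of Pr\"ahofer, reported in \cite{Ton}. Thin defects at a saddle point drive the counterexamples to homogenization in \cite{Zil,FS}. Equations for the eigenvalues of the Hessian and the associated envelopes are studied in \cite{Ob,HL,BR}. The passage from affine to general profiles follows \cite{Rez,LT}.

We do not determine the growth and roughness exponents in Wolf's conjecture, nor the rate functions. Moreover we work in discrete time with bounded jumps. This covers domino shuffling, but not the continuous-time dynamics of \cite{LT}.

\smallskip
{\bf Organization of the article.} Section \ref{sec:model} defines the models and states the results. Section \ref{sec:micro} collects elementary estimates and introduces the thresholds. The valley and ridge arguments are in Section \ref{sec:barriers}. In Section \ref{sec:ident} we identify the thresholds and deduce the results. The comparison principle is proved in the Appendix.

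\section{The model and the main result}\label{sec:model}

\subsection{Monotone growth models}
Fix $d\ge1$, and let $B(x,r)$ denote the closed Euclidean ball. Heights are defined on a set $\V\supset\Z^d$ that is a finite union of translates of $\Z^d$. The allowed slopes form a compact convex set $\cN\subset\R^d$ with non-empty interior. We put
\[
D(x)=\max_{p\in\cN}p\cdot x,\qquad 
\bar\Gamma=\{f:\R^d\to\R\ :\ f(y)-f(x)\le D(y-x)\ \text{for all }x,y\}.
\]
Let $\Sigma=\{0,1\}^m$, with the coordinatewise order.

\begin{defi}\label{def:model}
A \emph{monotone growth model} consists of a set $\Gamma\subset\R^\V$ of height functions, invariant under $\Z^d$-translations and under addition of integers, and a measurable map $\Phi:\Gamma\times\Sigma^{\Z^d}\to\Gamma$. We require that, for some $C_0,R\ge1$:
\begin{enumerate}
\item[(A1)] Every $h\in\Gamma$ satisfies $h(y)-h(x)\le D(y-x)+C_0$. Every $f\in\bar\Gamma$ is within $C_0$ of some $h\in\Gamma$, uniformly on $\V$.
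\item[(A2)] $\Phi$ commutes with translations and with the addition of integers to the height, and $|\Phi(h,\xi)-h|\le C_0$.
\item[(A3)] If $h\le h'$ and $\xi\le\xi'$ on $B(x,R)$, then $\Phi(h,\xi)(x)\le\Phi(h',\xi')(x)$.
\end{enumerate}
The noise $\omega=(\omega_{x,t})_{x\in\Z^d,t\ge1}$ is i.i.d., and each $\omega_{x,t}$ consists of $m$ independent Bernoulli variables with parameters in $(0,1)$. The height function started from $h\in\Gamma$ is given by $H(\cdot,0;h)=h$ and
\[
H(\cdot,t;h)=\Phi\big(H(\cdot,t-1;h),\omega_{\cdot,t}\big).
\]
\end{defi}

For example, let $\mathbf 1=(1,\dots,1)$ and let $\Gamma$ consist of the $h:\Z^d\to\Z$ with $h(x)\le h(x+e_i)$ and $h(x+\mathbf 1)\le h(x)+1$. For $d=2$ these are the height functions of lozenge tilings. Deposition and evaporation of cubes are the maps
\begin{align*}
\Phi^\uparrow(h,\xi)(x)&=\min\big\{h(x)+\xi_x,\ \min_i h(x+e_i),\ h(x-\mathbf 1)+1\big\},\\
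\Phi^\downarrow(h,\xi)(x)&=\max\big\{h(x)-1+\xi_x,\ \max_i h(x-e_i),\ h(x+\mathbf 1)-1\big\}.
\end{align*}
Any composition of such maps, using independent bits, is a monotone growth model. So is the domino shuffling height process with uniform weights \cite{Zhang}, after grouping a fixed number of steps into one and rescaling.

\subsection{Slopes and speed}
For each $p\in\cN$ fix $h^p\in\Gamma$ within $C_0$ of $x\mapsto p\cdot x$, and set
\[
G_p(t)=H(0,t;h^p).
\]
Let $G^+_p(t)$ and $G^-_p(t)$ be the values of $G_p(t)$ when all noise bits equal $1$, respectively $0$.

\begin{prop}\label{prop:speed}
There are Lipschitz functions $v_-\le v\le v_+$ on $\cN$, which coincide on $\partial\cN$, and a constant $C$ such that $|G_p^\pm(t)-v_\pm(p)t|\le C$ for all $p,t$. For every $\eps>0$ there is $c>0$ such that
\begin{equation}\label{eq:LLN}
\Pb\big(|G_p(t)-v(p)t|\ge\eps t\big)\le e^{-ct}\qquad\text{for all }p\in\cN,\ t\ge1/c .
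\end{equation}
\end{prop}

This is preliminary material, and we claim no novelty for it. The proof is a concentration argument of the kind used in \cite{GZ}.

Write $\lambda_1(X)\le\dots\le\lambda_d(X)$ for the eigenvalues of a symmetric matrix $X$. A $C^2$ function $\psi$ \emph{touches} $V$ from above at $p$ if $\psi(p)=V(p)$ and $\psi\ge V$ near $p$. Touching from below is defined likewise.

\begin{defi}\label{def:obstacle}
Let $1\le k\le d$ and let $V:\cN\to\R$ be continuous, with $v\le V\le v_+$.
\begin{enumerate}
\item $V$ is a \emph{$k$-subsolution} if $\lambda_k(D^2\psi(p))\ge0$ whenever $\psi$ touches $V$ from above at an interior point $p$ with $V(p)>v(p)$.
\item $V$ is a \emph{$k$-supersolution} if $\lambda_k(D^2\psi(p))\le0$ whenever $\psi$ touches $V$ from below at an interior point $p$ with $V(p)<v_+(p)$.
\end{enumerate}
It is a \emph{$k$-solution} if it is both.
\end{defi}

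In other words, a $k$-solution is a viscosity solution of $\lambda_k(D^2V)=0$ with lower obstacle $v$ and upper obstacle $v_+$.

\subsection{The large deviation exponents}
Let $f\in\bar\Gamma$ and let $h_L\in\Gamma$ be such that $L^{-1}h_L(\lfloor Lx\rfloor)\to f(x)$ locally uniformly. The rescaled height is
\[
H_L(x,t)=L^{-1}H(\lfloor Lx\rfloor,\lfloor Lt\rfloor;h_L).
\]

\begin{theorem}\label{th:main}
Consider any monotone growth model. For each $1\le k\le d$ there is a unique $k$-solution $V_k$. These functions are Lipschitz and
\[
v=:V_0\le V_1\le\dots\le V_d\le V_{d+1}:=v_+ .
\]
For $0\le k\le d+1$, let $u_k$ be the viscosity solution of $\partial_tu=V_k(\nabla u)$, $u(\cdot,0)=f$. For every compact $\mathcal K\subset\R^d\times\R_+$ and $\eps>0$ there are $c,A>0$ such that, for large $L$,
\begin{align}
\Pb\big(H_L\le u_k+\eps\ \text{on }\mathcal K\big)&\ge1-e^{-cL^{k+1}},\label{eq:mainup}\\
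\Pb\big(H_L\ge u_k-\eps\ \text{on }\mathcal K\big)&\ge e^{-L^{k}(\log L)^A}.\label{eq:mainlow}
\end{align}
In particular, if $1\le k\le d+1$ and $u_{k-1}(x,t)<y<u_k(x,t)$, then for suitable $c,A$ and large $L$,
\[
e^{-L^k(\log L)^A}\le\Pb\big(H_L(x,t)\ge y\big)\le e^{-cL^k}.
\]
If $y>u_{d+1}(x,t)$, this probability vanishes for large $L$.
\end{theorem}

\begin{rem}\label{rem:ext}
To define $u_k$, extend $V_k$ to a Lipschitz function on $\R^d$. Existence, uniqueness and comparison for Lipschitz viscosity solutions are then standard \cite{Barles}. Comparison with translates shows that $u_k(\cdot,t)\in\bar\Gamma$, so the choice of extension is irrelevant.
\end{rem}

\begin{rem}\label{rem:sym}
Changing the sign of the height and complementing the noise bits gives another monotone growth model, with speed $-v(-p)$ and maximal speed $-v_-(-p)$. Each statement about upper tails thus has a counterpart for lower tails.
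\end{rem}

We do not know whether the logarithmic factor in \eqref{eq:mainlow} can always be removed. It is absent in the following consequences. We call a slope $\rho$ \emph{active} if $v_-(\rho)<v(\rho)<v_+(\rho)$. Active slopes are interior, by Proposition \ref{prop:speed}. Some condition of this kind is needed for lower bounds, since Definition \ref{def:model} allows deterministic dynamics.

\begin{coro}[Signature]\label{cor:sign}
Suppose that $v$ is $C^2$ in the interior of $\cN$, and that $D^2v$ has everywhere $n_+$ positive and $n_-=d-n_+$ negative eigenvalues. If $\rho$ is active and $\eps>0$ is small enough, then \eqref{eq:signature} holds for the interface started from $h^\rho$.
\end{coro}

For $d=2$, call $v$ a \emph{saddle function} if at no interior point it is touched from below by a function with positive definite Hessian, or from above by a function with negative definite Hessian. When $v$ is $C^2$, this means exactly that $\det D^2v\le0$ everywhere.

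\begin{coro}[Wolf's dichotomy]\label{cor:wolf}
Let $d=2$.
\begin{enumerate}
\item If $v$ is a saddle function, then for all $f$, $h_L$, $\mathcal K$ and $\eps$ as above there is $c>0$ such that, for large $L$,
\[
\Pb\Big(\sup_{\mathcal K}|H_L-u_0|>\eps\Big)\le e^{-cL^2}.
\]
\item If the saddle property fails at an active slope $\rho$, then there are $\eps,C>0$ such that, for large $t$,
\[
\Pb\big(|G_\rho(t)-v(\rho)t|\ge\eps t\big)\ge e^{-Ct}.
\]
\end{enumerate}
\end{coro}

For domino shuffling with uniform weights, $\det D^2v<0$ in the interior of $\cN$ \cite{Zhang,CT}. So (1) applies, and sharpens the hydrodynamic limit of \cite{Zhang}.

Our last result concerns stationary states, about which nothing explicit is assumed. A law $\mu$ on $\Gamma$ is \emph{stationary} if, when $H(\cdot,0)$ has law $\mu$ and is independent of the noise, the law of $H(\cdot,t)-H(0,t)$ does not depend on $t$. It has \emph{slope} $\rho$ if $\osc_L(h)/L\to0$ in $\mu$-probability, where
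\[
\osc_L(h)=\max_{x\in\Z^d\cap B(0,L)}|h(x)-h(0)-\rho\cdot x| .
\]

\begin{coro}[Stationary states]\label{cor:stat}
Let $d=2$ and suppose that the saddle property fails at an active slope $\rho$. There are $\eps,C>0$ such that every stationary law $\mu$ of slope $\rho$ satisfies $\mu(\osc_L\ge\eps L)\ge e^{-CL}$ for large $L$.
\end{coro}

Suppose that a stationary state has free-field tails, in the sense that
\[
\mu\big(|h(x)-h(0)-\rho\cdot x|\ge y\big)\le2\exp\Big(-\frac{c\,y^2}{\log(2+|x|)}\Big).
\]
A union bound then contradicts the conclusion of Corollary \ref{cor:stat}. So at every active slope near which $v$ is $C^2$, such a state forces $\det D^2v(\rho)\le0$. Among monotone models, the AKPZ signature is thus a necessary condition for free-field behavior.

\section{Properties of the microscopic dynamics}\label{sec:micro}

In this section $C$ denotes constants that depend only on the model.

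\subsection{Comparison with affine profiles}
For $x\in\Z^d$ and integers $1\le r\le t$, let $G_p(x,t,r)$ be the variable $G_p(r)$ computed in the noise translated by $(x,t-r)$. It has the law of $G_p(r)$ and is increasing in the noise. It depends only on the noise in the cylinder
\[
\mathcal C(x,t,r)=B(x,Rr)\times(t-r,t].
\]
By (A2), $|G_p(x,t,r)|\le Cr$. Put $K=R+\sqrt d$.

\begin{lem}\label{lem:local}
For every noise, every initial condition and every $p\in\cN$,
\begin{equation}\label{eq:local}
\begin{aligned}
H(x,t)&\le G_p(x,t,r)+\max_{y}\big[H(y,t-r)-p\cdot(y-x)\big]+C,\\
H(x,t)&\ge G_p(x,t,r)+\min_{y}\big[H(y,t-r)-p\cdot(y-x)\big]-C,
\end{aligned}
\end{equation}
where $y$ ranges over $\Z^d\cap B(x,Kr)$. Moreover,
\begin{multline}\label{eq:lip}
|G_p(x,t,r)-G_{p'}(x',t',r')|\\ \le C\big(1+|x-x'|+|t-t'|+|r-r'|+r|p-p'|\big).
\end{multline}
\end{lem}

\begin{proof}
Let $M$ be the maximum in \eqref{eq:local}. By (A1), there is an integer $n\le M+C$ such that $H(\cdot,t-r)\le h^p(\cdot-x)+n$ on $\V\cap B(x,Rr)$. Iterating (A3) $r$ times gives the first inequality. The second is symmetric.

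For \eqref{eq:lip}, let $\tilde H$ be the evolution started from $h^p$ at time $t-r$. By \eqref{eq:local}, $G_p(x,t,r)$ is within $C$ of $\tilde H(x,t)-p\cdot x$. The dependence on $x$ is therefore controlled by (A1), and the dependence on the final time by (A2). If the evolution is started $n$ steps earlier, then at time $t-r$ it is within $C(n+1)$ of $p\cdot x$, and \eqref{eq:local} applies again. Finally, \eqref{eq:local} with slope $p'$ controls the dependence on $p$. This proves \eqref{eq:lip} when the two time intervals overlap. Otherwise it follows from $|G_p(x,t,r)|\le Cr$.
\end{proof}

\subsection{Existence of the speed}

\begin{proof}[Proof of Proposition \ref{prop:speed}]
Changing the noise at a single time changes all heights at that time by at most $2C_0$. By monotonicity, it changes all later heights by at most $2C_0+1$. With $a_r=\E G_p(r)$, the bounded differences inequality gives
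\begin{equation}\label{eq:azuma}
\Pb\big(|G_p(r)-a_r|\ge y\big)\le2e^{-y^2/(Cr)}.
\end{equation}
Applying \eqref{eq:local} on $n$ consecutive time intervals of length $r$, we get
\begin{equation}\label{eq:iter}
|G_p(nr)-na_r|\le n\Big(C+\max_{1\le j\le n,\ |x|\le Knr}|G_p(x,jr,r)-a_r|\Big).
\end{equation}
By \eqref{eq:azuma}, for $r\ge2$ the maximum has expectation at most $C\sqrt{r\log(nr)}$. Hence
\[
\Big|\frac{a_{nr}}{nr}-\frac{a_r}{r}\Big|\le C\sqrt{\frac{\log(nr)}r}.
\]
If $r\le r'\le r^2$, comparing both $a_r/r$ and $a_{r'}/r'$ with $a_{rr'}/(rr')$ shows that they differ by at most $C\sqrt{(\log r)/r}$. Chaining along $r,r^2,r^4,\dots$, we see that $a_r/r$ converges to a limit $v(p)$, uniformly in $p$. Together with \eqref{eq:azuma} this proves \eqref{eq:LLN}.

For constant noise, the analogue of \eqref{eq:iter} is $|G_p^\pm(nr)-nG_p^\pm(r)|\le Cn$. This gives the limits $v_\pm$ with the stated error. The three speeds are ordered by (A3) and Lipschitz by \eqref{eq:lip}.

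Let $p\in\partial\cN$, and choose $z\ne0$ with $p\cdot z=D(z)$. Take $x\in\Z^d$ within $\sqrt d$ of a large positive multiple of $z$, so that $\mathcal C(x,r,r)$ and $\mathcal C(0,r,r)$ are disjoint. Set the noise bits to $1$ in the first cylinder and to $0$ in the second. By (A1),
\[
H(x,r;h^p)-H(0,r;h^p)\le D(x)+C_0\le p\cdot x+C.
\]
Thus $G_p^+(r)\le G_p^-(r)+C$, and $v_+(p)=v_-(p)$.
\end{proof}

\subsection{Thresholds}
For $1\le k\le d$ and $p\in\cN$, define
\begin{align*}
U_k(p)&=\inf\big\{\kappa:\ \exists\,c>0,\ \ \Pb(G_p(r)\ge\kappa r)\le e^{-cr^{k+1}}\text{ for all large }r\big\},\\
W_k(p)&=\sup\big\{\kappa:\ \exists\,A>0,\ \ \Pb(G_p(r)\ge\kappa r)\ge e^{-r^k(\log r)^A}\text{ for all large }r\big\}.
\end{align*}
By Proposition \ref{prop:speed} and monotonicity in the noise,
\begin{equation}\label{eq:order}
v\le W_k\le U_k\le v_+ .
\end{equation}
Clearly $W_k$ is non-decreasing in $k$. By \eqref{eq:lip}, $U_k$ and $W_k$ are Lipschitz.

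Using \eqref{eq:lip} and a finite net of slopes, we can make the defining bounds uniform. For each $\eps>0$ there are $c,A,r_1>0$ such that, for all $p\in\cN$ and $r\ge r_1$,
\begin{align}
\Pb\big(G_p(r)\ge(U_k(p)+\eps)r\big)&\le e^{-cr^{k+1}},\label{eq:unifU}\\
\Pb\big(G_p(r)\ge(W_k(p)-\eps)r\big)&\ge e^{-r^k(\log r)^A}.\label{eq:unifW}
\end{align}
These bounds also hold for $k=0$ with $U_0=W_0=v$, by \eqref{eq:LLN}. They hold for $k=d+1$ with $U_{d+1}=W_{d+1}=v_+$, because setting all bits of a cylinder to $1$ has probability at least $e^{-Cr^{d+1}}$.

\section{Valleys and ridges}\label{sec:barriers}

\subsection{Barriers and backward paths}
Fix a slope $\rho$ and $s\in(0,1]$ with $B(\rho,s)\subset\cN$. Fix also $a\in\R^d$, $b\in\R$, a sign $\sigma\in\{+1,-1\}$, and a subspace $E\subset\R^d$ with orthogonal projection $\Pi$. The barrier depends on four further parameters:
\[
\theta\in(0,1),\qquad \ell\ge\theta^{-2},\qquad T\ge\ell/\theta\ \text{ an integer},\qquad z\in E\ \text{ with }|z|\le\theta T .
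\]
Unless we say otherwise, constants do not depend on these four. Define
\begin{gather*}
y(x,t)=\Pi\big(x+(t-T)a\big)-z,\qquad w(x,t)=\sqrt{\ell^2+|y(x,t)|^2},\\
\phi(x,t)=\rho\cdot x+\sigma s\,w(x,t)+bt .
\end{gather*}
The barrier $\phi$ is a valley if $\sigma=+1$ and a ridge if $\sigma=-1$. With $q=\sigma s\,y/w\in E$,
\begin{equation}\label{eq:deriv}
\nabla\phi=\rho+q,\qquad\partial_t\phi=b+a\cdot q .
\end{equation}
We always have $|q|\le s$. Outside the \emph{core} $\{|y|\le\ell\}$ we also have $|q|\ge s/2$. The function $w$ is $C$-Lipschitz in $(x,t)$, and the second derivatives of $\phi$ are bounded by $C/w$.

To a lattice point $(x,t)$ we attach the scale $r=r(x,t)=\lceil\theta w(x,t)\rceil$. Note that $\theta\ell\le r\le2\theta w$. If $r\le t$, we also attach to it the \emph{excess}
\[
\Delta(x,t)=G_{\nabla\phi(x,t)}(x,t,r)-r\,\partial_t\phi(x,t).
\]
A \emph{backward path} is a sequence of lattice points $(x_i,t_i)_{0\le i\le n}$ such that, with $r_i=r(x_i,t_i)$,
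\[
(x_0,t_0)=(0,T),\qquad t_{i+1}=t_i-r_i,\qquad|x_{i+1}-x_i|\le Kr_i,
\]
and $n$ is the first index for which $t_n<r_n$. All its points satisfy $|x_i|\le KT$.

\begin{lem}\label{lem:path}
There is $C_1$ such that the following holds when $\theta$ is small enough. We have $|\Delta(x,t)|\le C_1r(x,t)$, and for every noise there is a backward path with
\begin{equation}\label{eq:path}
\sigma\Big(G_\rho(T)-bT-\sum_{i<n}\Delta(x_i,t_i)\Big)\le C_1\theta T .
\end{equation}
\end{lem}

\begin{proof}
The bound on $\Delta$ follows from $|G_p(x,t,r)|\le Cr$. Let $e=H(\cdot,\cdot;h^\rho)-\phi$. For small $\theta$ we have $w\ge w(x,t)/2$ on $B(x,Kr)\times[t-r,t]$. So for $x'\in B(x,Kr)$, Taylor's formula gives
\[
\big|\phi(x',t-r)-\phi(x,t)-\nabla\phi(x,t)\cdot(x'-x)+r\partial_t\phi(x,t)\big|\le\frac{Cr^2}{w(x,t)}\le C\theta r .
\]
We insert this in \eqref{eq:local} with $p=\nabla\phi(x,t)$, using the first inequality if $\sigma=+1$ and the second if $\sigma=-1$. We obtain a point $x'\in\Z^d\cap B(x,Kr)$ such that
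\[
\sigma e(x,t)\le\sigma e(x',t-r)+\sigma\Delta(x,t)+C\theta r .
\]
The additive constant of \eqref{eq:local} has been absorbed, since $\theta r\ge\theta^2\ell\ge1$. Iterating from $(0,T)$ produces a backward path with
\[
\sigma e(0,T)\le\sigma e(x_n,t_n)+\sigma\sum_{i<n}\Delta(x_i,t_i)+C\theta T .
\]
Along the path $w\le CT$, so $t_n<r_n\le C\theta T$. By (A2),
\[
\sigma e(x_n,t_n)\le C(t_n+1)-s\,w(x_n,t_n)\le C\theta T .
\]
Finally $|\phi(0,T)-bT|\le\ell+|z|\le2\theta T$, and \eqref{eq:path} follows.
\end{proof}

\subsection{Valleys}

\begin{prop}\label{prop:valley}
For $1\le k\le d$, the function $U_k$ is a $k$-subsolution.
\end{prop}

\begin{proof}
Write $U=U_k$. Suppose that $\psi$ touches $U$ from above at an interior point $\rho$ with $U(\rho)>v(\rho)$, and that $\lambda_k(D^2\psi(\rho))<0$. Let $E$ be a $k$-dimensional subspace on which $D^2\psi(\rho)$ is negative definite, and let $a=\nabla\psi(\rho)$. Choosing first $s$ and then $\eta>0$ small, we have for $q\in E$
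\begin{equation}\label{eq:valleychoice}
\begin{aligned}
v(\rho+q)&\le U(\rho)+a\cdot q-2\eta&&\text{if }|q|\le s,\\
U(\rho+q)&\le U(\rho)+a\cdot q-2\eta&&\text{if }s/2\le|q|\le s .
\end{aligned}
\end{equation}
Take $\sigma=+1$ and $b=U(\rho)-\eta$. Fix $\theta$ so small that Lemma \ref{lem:path} applies and $C_1\theta\le\eta/4$. Let $\ell=r_0/\theta$, where the large integer $r_0$ is chosen at the end. We will show that the event
\[
\mathcal E=\{G_\rho(T)\ge(U(\rho)-\eta/2)T\}
\]
has probability at most $e^{-cT^{k+1}}$ for large $T$. This contradicts the definition of $U(\rho)$.

\smallskip
\emph{Step 1: bad points.} For a given offset $z$, call $(x,t)$ \emph{bad} if $\Delta(x,t)>0$.

By \eqref{eq:deriv} and \eqref{eq:valleychoice}, in the core we have $\partial_t\phi\ge v(\nabla\phi)+\eta$, and also $r_0\le r\le2r_0$. By \eqref{eq:LLN}, a core point is bad with probability at most $e^{-cr}$. Outside the core we have $\partial_t\phi\ge U(\nabla\phi)+\eta$. By \eqref{eq:unifU}, the probability is then at most $e^{-cr^{k+1}}$. Hence, once $r_0$ is large, in both cases
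\begin{equation}\label{eq:bad}
\Pb\big((x,t)\text{ is bad}\big)\le\exp\big(-c_1r^{k+1}/r_0^k\big),
\end{equation}
with $c_1>0$ independent of $r_0$, $T$ and $z$.

\smallskip
\emph{Step 2: every valley must fail.} Identify $E$ isometrically with $\R^k$, and let
\[
\mathcal Z=\{z\in\ell\Z^k:|z|\le\theta T\}.
\]
Then $|\mathcal Z|\ell^k\ge(\theta T/\sqrt k)^k$ and $|\mathcal Z|\le(3T/r_0)^k$. On $\mathcal E$, Lemma \ref{lem:path} provides for each $z\in\mathcal Z$ a backward path with total excess at least $\eta T/4$. Since $\Delta\le C_1r$, this path satisfies
\begin{equation}\label{eq:badtime}
\sum_{i<n:\ (x_i,t_i)\text{ bad}}r_i\ge\delta T,\qquad\delta=\frac\eta{4C_1}.
\end{equation}

\emph{Step 3: extracting independent failures.} Different paths may use the same noise. To handle this, consider a point $(x,t)$, of scale $r$, on the path with offset $z$. Its \emph{shadow} is the ball of center $(z,t)$ and radius $C_2r$ in $E\times\R$. We have $|y(x,t)|\le r/\theta$ and $\ell\le r/\theta$. We can therefore choose $C_2$, depending on $\theta$ but not on $r_0$, so that the shadow contains both of the following sets:
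\begin{enumerate}
\item[(a)] the image of $\mathcal C(x,t,r)$ under $(x',t')\mapsto\big(\Pi(x'+(t'-T)a),t'\big)$;
\item[(b)] the block $\big(z+[0,\ell)^k\big)\times(t-r,t]$.
\end{enumerate}
The map in (a) does not depend on $z$. So points with disjoint shadows have disjoint cylinders, even if they belong to different paths.

The blocks in (b) are pairwise disjoint, over all paths and all their points. By \eqref{eq:badtime}, the shadows of the bad points thus cover a volume of at least $|\mathcal Z|\ell^k\delta T$. The Vitali covering lemma gives a subfamily of bad points whose shadows are pairwise disjoint and cover the same set after dilation by $3$. The scales of these points satisfy
\begin{equation}\label{eq:vitali}
\sum r^{k+1}\ge c_2T^{k+1},
\end{equation}
where $c_2>0$ depends on $\theta$ and $\eta$, but not on $r_0$.

\smallskip
\emph{Step 4: union bound.} A \emph{marked system} is a choice, for each $z\in\mathcal Z$, of a backward path and of a subset of its points with index less than $n$. We have shown that on $\mathcal E$ there is a marked system whose marked points are all bad, have disjoint shadows, and satisfy \eqref{eq:vitali}. The last two conditions do not involve the noise. For a fixed system satisfying them, independence and \eqref{eq:bad} bound the probability that all marked points are bad by
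\[
\exp\big(-c_1c_2T^{k+1}/r_0^k\big).
\]

It remains to count the systems. At a point of scale $r\ge r_0$, the number of choices for the mark and for the next point is at most
\[
2(3Kr)^d\le\exp\Big(Cr\,\frac{\log r_0}{r_0}\Big).
\]
This step uses up a time $r$. By induction on the remaining time, there are at most $\exp(CT(\log r_0)/r_0)$ marked paths for each $z$. Using the upper bound on $|\mathcal Z|$, we conclude that
\[
\Pb(\mathcal E)\le\exp\Big(-\frac{T^{k+1}}{r_0^k}\Big[c_1c_2-C\,\frac{\log r_0}{r_0}\Big]\Big).
\]
We now fix $r_0$ so large that the bracket is positive.
\end{proof}

\subsection{Ridges}

\begin{prop}\label{prop:ridge}
Let $1\le k\le d$, and let $V$ be either $W_k$ or $v$. Suppose that $\psi$ touches $V$ from below at an interior point $\rho$ with $V(\rho)<v_+(\rho)$, and that $\lambda_k(D^2\psi(\rho))>0$. Then there are $\eta,C,A>0$ such that, for large $T$,
\[
\Pb\big(G_\rho(T)\ge(V(\rho)+\eta/2)T\big)\ge
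\begin{cases}
e^{-T^k(\log T)^A}&\text{if }V=W_k,\\
e^{-CT^k}&\text{if }V=v.
\end{cases}
\]
In particular, $W_k$ is a $k$-supersolution.
\end{prop}

\begin{proof}
The last sentence follows from the first case, whose conclusion contradicts the definition of $W_k(\rho)$.

Let $E$ be a subspace of dimension $d-k+1$ on which $D^2\psi(\rho)$ is positive definite, and let $a=\nabla\psi(\rho)$. Choose $s$ and $\eta$ such that, for $q\in E$,
\begin{equation}\label{eq:ridgechoice}
\begin{aligned}
v_+(\rho+q)&\ge V(\rho)+a\cdot q+2\eta&&\text{if }|q|\le s,\\
V(\rho+q)&\ge V(\rho)+a\cdot q+2\eta&&\text{if }s/2\le|q|\le s .
\end{aligned}
\end{equation}
Take $\sigma=-1$, $b=V(\rho)+\eta$ and $z=0$. Fix $\theta$ so small that Lemma \ref{lem:path} applies and $C_1\theta\le\eta/2$. Let $Q$ be the set of lattice points with $|x|\le KT$ and $r(x,t)\le t\le T$. By Lemma \ref{lem:path}, it suffices to bound from below the probability that $\Delta\ge0$ on all of $Q$. We take $\ell$ large but independent of $T$.

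\smallskip
\emph{The core.} Let $\mathcal A$ be the event that all noise bits equal $1$ in the cylinders of the core points of $Q$. These cylinders lie within distance $C\ell$ of $\{y=0\}$, which is an affine subspace of space-time of dimension $k$. They also lie within distance $CT$ of the origin. Hence $\Pb(\mathcal A)\ge\exp(-C_\ell T^k)$.

On $\mathcal A$, Proposition \ref{prop:speed} and \eqref{eq:ridgechoice} give $\Delta\ge\eta r-C$ at every core point of $Q$. This is non-negative when $\ell$ is large.

\smallskip
\emph{The slopes of the ridge.} For $j\ge0$ let $\ell_j=2^j\ell$, and let $Q_j$ be the set of points of $Q$ outside the core with $\ell_j\le w<2\ell_j$. This set is empty unless $\ell_j\le CT$. On $Q_j$ we have $\theta\ell_j\le r\le4\ell_j$.

Let $Q_j'$ be a maximal $\eps\ell_j$-separated subset of $Q_j$, with $\eps$ small. Comparing volumes gives
\begin{equation}\label{eq:net}
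|Q_j'|\le C_\eps(T/\ell_j)^k .
\end{equation}
Between two points of $Q_j$ at distance at most $\eps\ell_j$, the derivatives of $\phi$ differ by at most $C\eps$, and the scales by at most $C\eps\ell_j+1$. By \eqref{eq:lip}, their excesses differ by at most $C(\eps\ell_j+1)$. If $\eps$ is small and $\ell$ is large, this is at most $\eta\theta\ell_j/2$. Therefore
\[
\Delta\ge\eta r/2\ \text{ on }Q_j'\qquad\Longrightarrow\qquad\Delta\ge0\ \text{ on }Q_j .
\]

Outside the core, \eqref{eq:deriv} and \eqref{eq:ridgechoice} give $\partial_t\phi\le V(\nabla\phi)-\eta$. So at a point of $Q_j'$, with $p=\nabla\phi$,
\[
\Pb(\Delta\ge\eta r/2)\ge\Pb\big(G_p(r)\ge(V(p)-\eta/2)r\big)\ge\pi_j .
\]
If $V=W_k$, then by \eqref{eq:unifW} we can take $\pi_j=\exp(-(4\ell_j)^k(\log T)^{A'})$ for some $A'$. If $V=v$, then by \eqref{eq:LLN} we can take $\pi_j=1/2$.

\smallskip
All these events, as well as $\mathcal A$, are increasing in the noise. By Harris' inequality and \eqref{eq:net},
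\[
-\log\Pb(\Delta\ge0\text{ on }Q)\le C_\ell T^k+C_\eps\sum_{j:\ \ell_j\le CT}\Big(\frac T{\ell_j}\Big)^k\log\frac1{\pi_j}.
\]
The right side is $O(T^k(\log T)^{A'+1})$ in the first case and $O(T^k)$ in the second.
\end{proof}

\section{Identification of the thresholds}\label{sec:ident}

\subsection{Viscosity solution}
The following comparison principle is proved in the Appendix.

\begin{prop}\label{prop:comp}
If $U$ is a $k$-subsolution and $W$ is a $k$-supersolution, then $U\le W$.
\end{prop}

With Propositions \ref{prop:valley} and \ref{prop:ridge}, it gives $U_k\le W_k$. By \eqref{eq:order} the two thresholds coincide. The function
\[
V_k:=U_k=W_k
\]
is therefore a Lipschitz $k$-solution, non-decreasing in $k$. It is the only $k$-solution, again by Proposition \ref{prop:comp}. In particular,
\begin{equation}\label{eq:criterion}
V_k=v\quad\Longleftrightarrow\quad v\text{ is a $k$-supersolution},
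\end{equation}
since $v$ is trivially a $k$-subsolution.

\subsection{General initial profiles}

\begin{proof}[Proof of Theorem \ref{th:main}]
It remains to prove the probability bounds. Fix $0\le k\le d+1$. Enumerate a countable dense set of quadruples $(x,t,r,p)$ with $x\in\R^d$, $0<r\le t$ and $p\in\cN$. Let $\mathcal G_j^L$ be the event that
\begin{equation}\label{eq:good}
G_p\big(\lfloor Lx\rfloor,\lfloor Lt\rfloor,\lfloor Lr\rfloor\big)\le\big(V_k(p)+1/j\big)\lfloor Lr\rfloor
\end{equation}
for the first $j$ quadruples. By \eqref{eq:unifU}, $\Pb(\mathcal G_j^L)\ge1-e^{-c_jL^{k+1}}$ for large $L$. We claim that, for some $j$ and all large $L$, the event $\mathcal G^L_j$ implies $H_L\le u_k+\eps$ on $\mathcal K$. This proves \eqref{eq:mainup}.

If the claim fails, there are $L_j\to\infty$ and noises in $\mathcal G_j^{L_j}$ for which $H_{L_j}>u_k+\eps$ somewhere on $\mathcal K$. By (A1) and (A2), a subsequence of these functions converges locally uniformly to a Lipschitz function $u$, with $u(\cdot,0)=f$ and $u(\cdot,t)\in\bar\Gamma$. By \eqref{eq:local} and \eqref{eq:good},
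\begin{equation}\label{eq:limitineq}
u(x,t)\le rV_k(p)+\max_{|y-x|\le Kr}\big[u(y,t-r)-p\cdot(y-x)\big]
\end{equation}
for every quadruple in our list. By continuity this holds for all quadruples.

Let a smooth function $\varphi$ touch $u$ from above at $(x,t)$, with $t>0$. Since $u(\cdot,t)\in\bar\Gamma$, the slope $p=\nabla\varphi(x,t)$ belongs to $\cN$. For small $r$, inequality \eqref{eq:limitineq} gives
\[
\varphi(x,t)\le rV_k(p)+\varphi(x,t)-r\partial_t\varphi(x,t)+O(r^2).
\]
Thus $\partial_t\varphi\le V_k(\nabla\varphi)$ at $(x,t)$, and $u$ is a viscosity subsolution. By comparison $u\le u_k$, which is a contradiction.

For \eqref{eq:mainlow}, reverse the inequality in \eqref{eq:good} and replace $1/j$ by $-1/j$. The resulting events are increasing. By \eqref{eq:unifW} and Harris' inequality, the first $j$ of them hold together with probability at least $\exp(-L^k(\log L)^{A_j})$, for large $L$. The same compactness argument, with the second line of \eqref{eq:local}, now produces a viscosity supersolution. Hence for some $j$ and all large $L$ these events imply $H_L\ge u_k-\eps$ on $\mathcal K$.

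The two-sided bound follows from \eqref{eq:mainup} with $k-1$ and \eqref{eq:mainlow} with $k$. For the last assertion, note that when $k=d+1$ the event $\mathcal G_j^L$ holds for every noise once $L$ is large.
\end{proof}

\subsection{Conclusion}
By Remark \ref{rem:sym}, it suffices in each of the following proofs to treat upper tails.

\begin{proof}[Proof of Corollary \ref{cor:sign}]
We first bound the probability from above. If $n_-=0$, we use \eqref{eq:LLN}. If $n_-\ge1$, then $\lambda_{n_-}(D^2v)<0$ everywhere. A function touching $v$ from below has a smaller Hessian, so $v$ is an $n_-$-supersolution. By \eqref{eq:criterion}, $U_{n_-}=v$, and the probability is at most $\exp(-ct^{1+n_-})$.

For the lower bound, suppose first that $n_-<d$. Then $\lambda_{n_-+1}(D^2v(\rho))>0$, and we apply Proposition \ref{prop:ridge} with $V=\psi=v$ and $k=n_-+1$. If $n_-=d$, we take $\eps<v_+(\rho)-v(\rho)$ and set all bits of $\mathcal C(0,t,t)$ to $1$.
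\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:wolf}]
A saddle function is a $1$-supersolution, so $V_1=v$ by \eqref{eq:criterion}. Part (1) is then \eqref{eq:mainup} with $k=1$. For part (2), we may assume by symmetry that $v$ is touched from below at $\rho$ by a function with positive definite Hessian. We then apply Proposition \ref{prop:ridge} with $V=v$ and $k=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stat}]
As in the previous proof, we may assume that there is $\eta>0$ with $\Pb(G_\rho(T)\ge(v(\rho)+\eta)T)\ge e^{-CT}$ for large $T$. Let $T=\lfloor L/(5K)\rfloor$ and $x=\lceil3KT\rceil e_1$. Start the dynamics from $\mu$, and consider the three events
\begin{gather*}
\osc_L(H(\cdot,0))\le\eta T/8,\\
G_\rho(0,T,T)\ge(v(\rho)+\eta)T,\qquad G_\rho(x,T,T)\le(v(\rho)+\eta/4)T .
\end{gather*}
They are independent, since the two cylinders are disjoint. The first and the third have probability tending to $1$. On their intersection, \eqref{eq:local} gives
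\[
H(0,T)-H(x,T)+\rho\cdot x\ge\eta T/2-C .
\]
By stationarity, $\mu(\osc_L\ge\eta T/3)\ge\frac12e^{-CT}$ for large $L$.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:comp}}

We use the doubling of variables method of \cite{CIL}. Suppose that $M=\max_\cN(U-W)>0$, and fix $\delta>0$ with $\delta\max_{p\in\cN}|p|^2\le M/2$. Let $(p_\eps,q_\eps)$ maximize
\[
U(p)+\delta|p|^2-W(q)-\frac{|p-q|^2}{2\eps}
\]
over $\cN\times\cN$. The maximum is at least $M$. So along a sequence $\eps\to0$, both $p_\eps$ and $q_\eps$ converge to a point $p_0$ with $U(p_0)-W(p_0)\ge M/2$. It follows that
\[
v(p_0)\le W(p_0)<U(p_0)\le v_+(p_0).
\]
Since $v=v_+$ on $\partial\cN$, the point $p_0$ is interior. Moreover $U>v$ and $W<v_+$ on a neighborhood of $p_0$, which contains $p_\eps$ and $q_\eps$ for small $\eps$.

Fix such an $\eps$. The theorem on sums \cite[Theorem 3.2]{CIL} provides symmetric matrices $X\le Y$ with the following properties. The matrix $X$ is a limit of Hessians of functions touching $U+\delta|\cdot|^2$ from above at points tending to $p_\eps$. The matrix $Y$ is a limit of Hessians of functions touching $W$ from below at points tending to $q_\eps$. Since $\lambda_k$ is continuous, Definition \ref{def:obstacle} gives $\lambda_k(X)\ge2\delta$ and $\lambda_k(Y)\le0$. But $X\le Y$ implies $\lambda_k(X)\le\lambda_k(Y)$, a contradiction.\qed

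\end{document}
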